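# Future stability of decelerating FLRW spacetimes via the conformal hyperboloidal energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study compactly supported perturbations of the spatially flat, decelerating FLRW spacetimes with topology $\mathbb R^3$ and no cosmological constant. The matter is either a massless Vlasov field or a scalar field with an exponential (possibly vanishing) potential. With no symmetry assumption, we prove that the perturbed spacetime is future geodesically complete and that its metric converges to the background at almost the rate of linear waves. For Vlasov matter this removes spherical symmetry from a stability theorem of Taylor. For scalar fields it covers every decelerating power law. The main tool is a conformal energy on hyperboloids, in which the scaling vector field is the multiplier for both the metric and the matter.

## 1. Introduction

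**Aim of this paper.** We address the future stability of the Friedmann–Lemaître–Robertson–Walker (FLRW) metrics
$$\bar g_\circ=\tau^{2q}\eta,\qquad \eta=-d\tau^2+|dx|^2,\qquad (\tau,x)\in(0,\infty)\times\mathbb R^3,\quad q>0. \tag{1.1}$$
The scale factor grows like proper time to the power $q/(1+q)<1$, so the expansion decelerates. There is no cosmological horizon, and the problem cannot be localized in space.

Our starting point is the work of LeFloch, Oliver, and Tsutsumi [14] on a wave-Klein-Gordon model. Within the hyperboloidal method [10, 12, 13], they derived fractional Morawetz estimates (see also [15]) by applying multipliers to a conformally rescaled wave. They found that the scaling vector field is the most effective of these multipliers. We carry this idea over to cosmology, with three further ingredients:

- (i) the *conformal weight* $\Omega=t$, for which the flux of the scaling field is a sum of squares controlling the undifferentiated metric;
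- (ii) a *kinetic version* of this energy, whose weight matches a null structure of the Vlasov equation;
- (iii) an estimate for the *linear coupling* with the background matter, which is scale-critical and neither small nor signed.

In the conformal energy, the coupling is small near the light cone. Away from the cone, we control it by velocity averaging at short wavelengths and by ordinary differential equations at long wavelengths.

**The systems of interest.** Model (V) is the Einstein–massless Vlasov system. The unknown $f\ge0$ is defined on future null covectors and is constant along the geodesic flow, while
$$\mathrm{Ric}_{\mu\nu}(\bar g)=\int_{\mathbb R^3} f\,\frac{p_\mu p_\nu}{\bar g^{0\alpha}p_\alpha}\,\frac{dp_1dp_2dp_3}{|\det\bar g|^{1/2}}. \tag{1.2}$$
It is solved by (1.1) with $q=1$ and any $f_\circ(|p|)$ such that $\frac{4\pi}3\int_0^\infty f_\circ|p|^3d|p|=1$. Here $|p|^2=p_1^2+p_2^2+p_3^2$, and the normalization can always be reached by scaling. Distribution functions are assumed smooth in the polar coordinates of $p$, and rapidly decreasing in $|p|$ together with their derivatives.

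Model (S) is the Einstein–scalar field system
$$\mathrm{Ric}(\bar g)=d\phi\otimes d\phi+V(\phi)\bar g,\qquad \Box_{\bar g}\phi=V'(\phi),\qquad V(\phi)=q(2q-1)e^{-c\phi/q}, \tag{1.3}$$
where $q>0$ is arbitrary and $c=\sqrt{2q(q+1)}$. It is solved by (1.1) and $\phi_\circ=c\log\tau$. The value $q=1/2$ gives the massless scalar field.

**Earlier work on FLRW spacetimes.** Ringström [19] proved the stability of accelerated power laws. For model (V), Taylor [23] proved stability under compactly supported, *spherically symmetric* perturbations. For model (S), Bernhardt [1] proved stability on the torus when $q>2$, and suggested that dispersion should improve stability on $\mathbb R^3$. For $q=1/2$, stability toward the big bang is due to Rodnianski and Speck [21]. We also refer to [2] for Einstein–de Sitter universes, and to [5, 9, 16, 22] for wave and kinetic equations on fixed decelerating backgrounds. As far as we know, future stability on $\mathbb R^3$ without symmetry was open for (V), and for (S) with any $q$.

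**Notation and outline.** Greek indices range over $0,\dots,3$ and Latin ones over $1,2,3$. We write $\partial$ for the spacetime gradient and $\nabla$ for the spatial one. On the unit sphere, $\nabla^\omega=(\nabla^\omega_i)$ is the tangential gradient, $\langle\cdot\rangle$ is the mean value, and $\|\Theta\|_\omega=\langle|\Theta|^2\rangle^{1/2}$. Implicit constants depend only on the parameters $q,R,N,\sigma,\delta$ introduced below. Other dependencies are shown by subscripts.

Section 2 states the results. Section 3 derives the multiplier identities, and Section 4 reduces the field equations. The energy estimates are proved in Section 5, and the stability theorem in Section 6. Two computations are left to Appendix A.

## 2. Statement of the main results

### 2.1 The hyperboloidal foliation

**Conformal unknowns.** We set
$$\bar g=\tau^{2q}g,\qquad g=\eta+h,\qquad \phi=c\log\tau+\varphi,\qquad u=(h,\varphi),\qquad \psi=\tau^qu,$$
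and treat Cartesian components as scalars.

In model (V), a future null covector has the form $|p|(-H,\omega)$ with $\omega\in\mathbb S^2$. The function $H=H(h,\omega)$ is smooth for small $h$, and
$$H=1-\tfrac12h_{\mu\nu}\ell^\mu\ell^\nu+O(|h|^2),\qquad \ell^\mu=(1,\omega),\quad \ell_\mu=(-1,\omega). \tag{2.1}$$
Null geodesics follow the Hamiltonian $|p|H$. Thus $dx/d\tau=v:=H\omega+\nabla^\omega H$ and $dp/d\tau=-|p|\nabla H$. As is customary in cosmology, we integrate out $|p|$ and define the intensity
$$1+\theta(\tau,x,\omega)=\frac{4\pi}3\int_0^\infty f\,|p|^3\,d|p|.$$
The right-hand side of (1.2) depends on $f$ only through $\theta$. Integrating the Vlasov equation by parts in $|p|$ gives
$$\mathbf X\theta=-4(1+\theta)\,\omega\cdot\nabla H,\qquad \mathbf X:=\partial_\tau+v\cdot\nabla-\nabla H\cdot\nabla^\omega. \tag{2.2}$$
We write $\mathbf X=\mathbf X_0+\mathbf Y$, with $\mathbf X_0=\partial_\tau+\omega\cdot\nabla$.

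The two models are treated together. In (V) we put $q=1$ and $c=\varphi=0$. In (S) we put $\theta=0$ and discard all statements about $\mathbf X$.

**Spacetime slices.** The perturbation is prescribed at $\tau=1$ and supported in $r=|x|\le R$, where $R\ge1$ is arbitrary. Let
$$t=x^0=\tau+R,\qquad s=\sqrt{t^2-r^2},\qquad y=x/t,\qquad \mathcal K=\{\tau\ge1,\ r\le t-1\}.$$
The level sets of $s$ are denoted by $\mathcal H_s$, for $s\ge s_0:=R+1$. In $\mathcal K$ one has $\tau\approx t$ and $s\le t\le s^2$.

**Vector fields.** The letter $Z$ stands for any of
$$\partial_\alpha,\qquad L_i=t\partial_i+x^i\partial_t,\qquad \Omega_{ij}=x^i\partial_j-x^j\partial_i,\qquad S=x^\alpha\partial_\alpha.$$
Following Fajman, Joudioux, and Smulevici [7], we lift these fields to functions of $(t,x,\omega)$:
$$\widehat L_i=L_i+\nabla^\omega_i,\qquad \widehat\Omega_{ij}=\Omega_{ij}+\omega_i\nabla^\omega_j-\omega_j\nabla^\omega_i,\qquad \widehat\partial_\alpha=\partial_\alpha,\qquad\widehat S=S.$$
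The lifts span a Lie algebra. We put $|F|_k=\sum_{|I|\le k}|\widehat Z^IF|$, and omit the hats when $F$ is independent of $\omega$.

### 2.2 Functional spaces of interest

**Conformal norms.** We use the scale-invariant norm
$$\|F\|_s^2=\int_{\mathcal H_s}F^2\,\frac{dx}{t^3}.$$
Given $\chi(t,x)$, let $\widetilde\chi=t\chi$. Let also $w=t-x\cdot\omega=-\eta(S,\ell)$. The wave and kinetic energy densities are
$$e[\chi]^2=(S\widetilde\chi)^2+(y^iL_i\widetilde\chi)^2+\frac{s^2}{t^2}\Big(\sum_i(L_i\widetilde\chi)^2+2\widetilde\chi^2\Big),\qquad n[\Theta]=\|tw\Theta\|_\omega.$$

**High-order norms.** We define
$$e_k=\sum_{|I|\le k}e[Z^I\psi],\qquad n_k=\sum_{|I|\le k}n[\widehat Z^I\theta],\qquad P_k=e_k+n_k+t|\psi|_k.$$
For a fixed integer $N\geq 8$, we set $E_W(s)=\|e_N\|_s$, $E_V(s)=\|n_N\|_s$, and $E=E_W+E_V$.

### 2.3 Stability theory for the FLRW spacetimes

**Main statement.** An initial data set on $\mathbb R^3$ consists of a metric $g_0$, a second fundamental form $K_0$, and matter data, subject to the constraint equations. The matter data are $f_0$, with intensity $1+\theta_0$, or the value $\phi_0$ and normal derivative $\phi_1$ of the scalar field. With $g_E$ the Euclidean metric, the background has $(g_0,K_0)=(g_E,qg_E)$.

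**Theorem 2.1 (Future stability without symmetry).** *Consider model (V), or model (S) with any $q>0$. Fix $R\ge1$, $N\ge8$, and*
$$\max(q-2,0)<\sigma<q.$$
*There exists $\epsilon_0>0$ with the following property. Take any smooth initial data set which agrees, for $|x|\ge R$, with the FLRW data at $\tau=1$ and satisfies*
$$\|g_0-g_E\|_{H^{N+1}}+\|K_0-qg_E\|_{H^N}+\|\theta_0\|_{H^N(\mathbb R^3\times\mathbb S^2)}+\|\phi_0\|_{H^{N+1}}+\|\phi_1-c\|_{H^N}\le\epsilon\le\epsilon_0.$$
*Then its maximal future development is future causally geodesically complete. It is covered by coordinates $(\tau,x)\in[1,\infty)\times\mathbb R^3$ in which it equals the FLRW solution outside $\mathcal K$. For all $s\ge s_0$,*
$$E(s)\lesssim\epsilon s^\sigma,\qquad |u|_{N-3}\lesssim\epsilon\,t^{-1-q}s^\sigma\log s,\qquad \langle|\theta|_{N-3}\rangle\lesssim\epsilon\,t^{-1}s^{\sigma-1}\log s. \tag{2.3}$$

When $q\le2$, which includes Vlasov matter and the massless scalar field, $\sigma$ is arbitrarily small and the conformal energy is almost bounded. For every $q$, the perturbation $u$ decays like $\tau^{-\min(1+q,3)}$ up to an arbitrarily small loss. This is the rate found for linear waves in [16]. Perturbations without compact support are not treated here.

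Admissible data without symmetry are plentiful.

- In (V), take any small compactly supported perturbation $(g_0,K_0)$. Put $f_0=(1+\theta_0)f_\circ$, with $\theta_0$ affine in $\omega$. At each point, the constraints form an invertible linear system for the four coefficients of $\theta_0$.
- In (S), take any such $g_0$, together with $K_0=qg_0$, $\phi_0=0$, and $\phi_1=(c^2+\mathrm{Scal}(g_0))^{1/2}$.

**Main energy estimates.** The first inequality below is the counterpart, on a perturbed metric, of the case $a=1/2$ of the hierarchy in [14].

**Theorem 2.2 (Conformal energy estimates for the scaling multiplier).** *Given $\delta>0$, there exists $\epsilon_1>0$ with the following property. Suppose that $\psi$ is supported in $\mathcal K$ and that*
$$t|\psi|_{N-3}\le\epsilon_1s^{q-\delta},\qquad s_0\le s\le s_1. \tag{2.4}$$
*Then, for smooth $\chi,\Theta$ supported in $\mathcal K$ and for $s\in[s_0,s_1]$,*
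$$\|e[\chi]\|_s\lesssim\|e[\chi]\|_{s_0}+\int_{s_0}^s\big\|s'^2t\,g^{\alpha\beta}\partial_\alpha\partial_\beta\chi\big\|_{s'}\frac{ds'}{s'}, \tag{2.5}$$
*and, when $q=1$,*
$$\|n[\Theta]\|_s\lesssim\|n[\Theta]\|_{s_0}+\int_{s_0}^s\big\|s'^2t\,\|\mathbf X\Theta\|_\omega\big\|_{s'}\frac{ds'}{s'}. \tag{2.6}$$

## 3. Conformal multiplier identities for waves and particles

For a smooth vector field $J$ supported in $\mathcal K$, the divergence theorem gives
$$\frac d{ds}\int_{\mathcal H_s}(J^0-y^iJ^i)\,dx=\int_{\mathcal H_s}\frac st\,\partial_\alpha J^\alpha\,dx. \tag{3.1}$$

### 3.1 The wave equation

The weights used in [14] are $\Omega=r$ and $\Omega=s^2$. For our choice $\Omega=t$, the metric $\Omega^{-2}\eta$ is that of de Sitter space, and $S$ is one of its Killing fields. We put $G^{\alpha\beta}=g^{\alpha\beta}-\eta^{\alpha\beta}$ and $x_\alpha=(-t,x)$.

**Proposition 3.1 (Wave identity).** *One has*
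$$s\frac d{ds}\int_{\mathcal H_s}\big(e[\chi]^2+\mathcal R\big)\frac{dx}{t^3}=\int_{\mathcal H_s}s^2\Big((SG^{\alpha\beta})\partial_\alpha\widetilde\chi\,\partial_\beta\widetilde\chi-2\mathcal P\,S\widetilde\chi\Big)\frac{dx}{t^3}, \tag{3.2}$$
*where*
$$\begin{aligned}\mathcal R&=2x_\alpha G^{\alpha\beta}\partial_\beta\widetilde\chi\,S\widetilde\chi+s^2G^{\alpha\beta}\partial_\alpha\widetilde\chi\,\partial_\beta\widetilde\chi,\\ \mathcal P&=t\,g^{\alpha\beta}\partial_\alpha\partial_\beta\chi+\partial_\alpha G^{\alpha\beta}\,\partial_\beta\widetilde\chi-2t^{-2}G^{00}\widetilde\chi.\end{aligned}$$

*Proof.* Expanding $\chi=\widetilde\chi/t$ shows that $\mathcal P=t^2\partial_\alpha(t^{-2}g^{\alpha\beta}\partial_\beta\widetilde\chi)-2t^{-2}\widetilde\chi$. Consider the current
$$J^\alpha=t^{-2}\Big(x^\alpha\big(g^{\mu\nu}\partial_\mu\widetilde\chi\,\partial_\nu\widetilde\chi+2t^{-2}\widetilde\chi^2\big)-2g^{\alpha\beta}\partial_\beta\widetilde\chi\,S\widetilde\chi\Big).$$
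From $\partial_\alpha x^\alpha=4$, $St=t$, and $[\partial_\alpha,S]=\partial_\alpha$, we obtain
$$t^2\partial_\alpha J^\alpha=(SG^{\alpha\beta})\partial_\alpha\widetilde\chi\,\partial_\beta\widetilde\chi-2\mathcal P\,S\widetilde\chi.$$
Next, the algebraic identity
$$s^2\eta^{\mu\nu}\partial_\mu\widetilde\chi\,\partial_\nu\widetilde\chi=-(S\widetilde\chi)^2+(y^iL_i\widetilde\chi)^2+\frac{s^2}{t^2}\sum_i(L_i\widetilde\chi)^2$$
gives $J^0-y^iJ^i=-x_\alpha J^\alpha/t=t^{-3}(e[\chi]^2+\mathcal R)$. It remains to apply (3.1). ∎

### 3.2 The transport equation

Let $\operatorname{div}\mathbf X$ be the divergence with respect to $dt\,dx\,d\omega$. By (2.2), $|\operatorname{div}\mathbf X|\lesssim|\partial h|$. Since $\mathbf X_0w=0$, applying (3.1) to $J=\langle w\Theta^2(1,v)\rangle$ gives
$$s\frac d{ds}\int_{\mathcal H_s}\big\langle t^2w(t-x\cdot v)\Theta^2\big\rangle\frac{dx}{t^3}=\int_{\mathcal H_s}s^2t^2\big\langle2w\Theta\,\mathbf X\Theta+(\mathbf Yw+w\operatorname{div}\mathbf X)\Theta^2\big\rangle\frac{dx}{t^3}. \tag{3.3}$$

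## 4. Field equations in conformal wave coordinates

### 4.1 The reduced system

We impose on the Christoffel symbols of $g$ the condition
$$\Gamma_\nu:=g_{\nu\mu}g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=\frac2\tau\big(q\,h_{0\nu}+c\,\varphi\,\tau_\nu\big),\qquad\tau_\nu:=\partial_\nu\tau. \tag{4.1}$$
At the linear level, this type of gauge goes back to [11]. Related nonlinear gauges appear in [1, 17, 19]. The *reduced system* is obtained by substituting (4.1) for the contracted symbols in the field equations.

By a *quadratic term* we mean a finite sum of expressions of two kinds:

- $a(u)\,u'u''$, where $u'$ and $u''$ are components of $(\partial u,u/\tau)$;
- $\tau^{-2}\langle a(u,\omega)\theta\rangle$, where $a(0,\omega)=0$.

In both cases $a$ is smooth for small $u$. The next two lemmas are proved in Appendix A.

**Lemma 4.1 (Second-order form).** *The reduced system consists of (2.2) and*
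$$g^{\alpha\beta}\partial_\alpha\partial_\beta\psi=W+\tau^qQ,\qquad W:=\tau^{-2}M\psi-6\tau^{-1}\langle\theta\,\ell_\mu\ell_\nu\rangle, \tag{4.2}$$
*where $M$ is a constant matrix and $Q$ is a quadratic term.*

The second-order system admits growing homogeneous modes which violate the gauge. As Bernhardt [1] does for spatial averages, we exclude them by evolving $h_{0\nu}$ with (4.1) itself.

**Lemma 4.2 (First-order form).** *Suppose that the reduced system and (4.1) hold. Then $U=(u,\tau\partial_\tau h_{ij},\tau\partial_\tau\varphi,\theta)$, which takes values in a space $\mathbb R^d\oplus L^2(\mathbb S^2)$, satisfies*
$$\tau\partial_\tau U=BU+B_1(\tau\nabla)U+\mathcal N. \tag{4.3}$$
*Here $B$ is a bounded operator with spectrum in $\{\operatorname{Re}\lambda\le\max(2-q,0)\}$. The polynomial $B_1$ has degree two, bounded operator coefficients, and no constant term. Finally,*
$$|\mathcal N|\lesssim(|u|+\tau|\partial u|)^2+|u|\big(\tau^2|\partial^2u|+\langle|\theta|\rangle\big)+\tau\|\mathbf Y\theta\|_\omega+\tau|\partial h|\,\|\theta\|_\omega. \tag{4.4}$$

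### 4.2 Local theory

At $\tau=1$ we take $g_{00}=-1$, $g_{0i}=0$, $g_{ij}=(g_0)_{ij}$, and $\partial_\tau g_{ij}=2(K_0-qg_0)_{ij}$. We determine $\partial_\tau g_{0\nu}$ from (4.1). The data $(u,\partial_\tau u,\theta)$ are then supported in $r\le R$, and are $O(\epsilon)$ in $H^{N+1}\times H^N\times H^N$.

The reduced system couples quasilinear wave equations to a transport equation along null geodesics, and averaging in $\omega$ is bounded on Sobolev spaces. The classical energy method therefore applies [4, 10, 20]. It gives existence, uniqueness in domains of dependence, persistence of smoothness, and continuation as long as the above norm stays bounded on uniformly spacelike slices. In particular, $(u,\theta)$ is supported in $\mathcal K$. For small $\epsilon$, the solution exists and is $O(\epsilon)$ on the compact set $\mathcal K\cap\{s\le s_0\}$, and $E(s_0)\lesssim\epsilon$.

We recover $f$ by transporting $f_0$ along null geodesics. Its intensity solves (2.2), and hence equals $1+\theta$.

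Let $D_\nu$ be the difference between the two sides of (4.1). The reduced equations differ from the field equations by $\partial_{(\mu}D_{\nu)}$ and by terms linear in $D$. The Bianchi identity thus yields a homogeneous linear wave system for $D$, whose Cauchy data vanish by the constraints. So (4.1) and the field equations hold wherever the solution exists.

## 5. Conformal hyperboloidal energy estimates

### 5.1 Organization of this section

We first determine what the energy densities control. We then exhibit the null structure of $\mathbf Y$, prove Theorem 2.2, and estimate the commuted equations. All pointwise statements are made in $\mathcal K$.

### 5.2 Preliminary estimates

For real $a$, one has $|t^a|_k+|\tau^a|_k\lesssim t^a$ and $|y|_k\lesssim1$. We also use
$$[\mathbf X_0,\widehat L_i]=\omega_i\mathbf X_0,\qquad[\mathbf X_0,S]=\mathbf X_0,\qquad L_i\langle\Theta\rangle=\langle\widehat L_i\Theta-2\omega_i\Theta\rangle. \tag{5.1}$$
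Translations and rotations commute with $\mathbf X_0$, and $Z\langle\Theta\rangle=\langle\widehat Z\Theta\rangle$ unless $Z$ is a boost.

**Lemma 5.1 (Estimates for the weights).** *With $z=x-t\omega$,*
$$w\ge1,\qquad|z|^2+s^2=2tw,\qquad\langle w^{-2}\rangle=s^{-2},\qquad|w|_k\lesssim w,\qquad|z|_k\lesssim tw/s.$$

*Proof.* We have $w\ge t-r\ge1$, and the two equalities are direct computations. Moreover $\widehat L_iw=-\omega_iw$ and $\widehat L_iz^j=-\omega_jz^i$. Rotations and $S$ act linearly on $w$ and on $z$, while translations send them to polynomials in $\omega$. Hence $|w|_k\lesssim w$ and $|z|_k\lesssim|z|+1\lesssim\sqrt{tw}\lesssim tw/s$. ∎

**Lemma 5.2 (Control by the energy densities).** *One has $|\partial\widetilde\chi|\lesssim ts^{-2}e[\chi]$, and*
$$s^2|\partial\psi|_k+s|\psi|_{k+1}\lesssim e_k\lesssim t|\psi|_{k+1},\qquad\langle|\theta|_k\rangle\le(ts)^{-1}n_k. \tag{5.2}$$
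*Consequently,*
$$|\partial u|_k+t^{-1}|u|_k\lesssim t^{-q}s^{-2}e_k,\qquad|u|_{k+1}\lesssim t^{-q}s^{-1}e_k,\qquad|u|_k\lesssim t^{-1-q}P_k. \tag{5.3}$$

*Proof.* The first claim follows from
$$\frac{s^2}t\partial_t=S-y^iL_i,\qquad\partial_i=t^{-1}L_i-y^i\partial_t.$$
Since $\Omega_{ij}=y^iL_j-y^jL_i$, we deduce that $s^2|\partial\chi|+s|\chi|_1\lesssim e[\chi]\lesssim t|\chi|_1$. We apply this to $\chi=Z^I\psi$, noting that $[Z,\partial_\alpha]$ is a constant combination of translations. The bound on $\theta$ follows from Cauchy–Schwarz and $\langle w^{-2}\rangle=s^{-2}$. Finally, (5.3) follows from $u=\tau^{-q}\psi$. ∎

**Lemma 5.3 (Hardy and Sobolev inequalities).** *One has*
$$\sup_{\mathcal H_s}\big(t|\psi|_{N-3}+n_{N-3}+P_{N-4}\big)\lesssim\|P_N\|_s\lesssim E(s)\log s. \tag{5.4}$$

*Proof.* Parametrize $\mathcal H_s$ by $x$, so that $L_i=t\,\partial/\partial x^i$ and $y^iL_i=r\,\partial/\partial r$. Where $r\le s$, we have $|\widetilde\chi|\lesssim e[\chi]$. Where $r\ge s$, the measure $t^{-3}dx$ is comparable to $d(\log r)$ times the measure of the sphere. Moreover, $\widetilde\chi$ vanishes for $r\ge s^2$. The Poincaré inequality on an interval of length $\log s$ thus gives $\|\widetilde\chi\|_s\lesssim\|e[\chi]\|_s\log s$. This proves the second inequality.

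For the first, fix $(t_*,x_*)\in\mathcal H_s$. On the ball $|x-x_*|\le t_*/2$ we have $t\approx t_*$. Rescaling the embedding $W^{3,1}\subset L^\infty$ to this ball gives
$$|F(t_*,x_*)|\lesssim\sum_{|J|\le3}\int_{\mathcal H_s}|L^JF|\,\frac{dx}{t^3}.$$
Take $F=|tZ^I\psi|^2$ or $F=n[\widehat Z^I\theta]^2$, with $|I|\le N-3$. By (5.1) and Lemma 5.1, $|L^JF|\lesssim P_N^2$. Lastly, $e_{N-4}\lesssim t|\psi|_{N-3}$. ∎

For the rest of this section we assume (2.4), so that
$$t|u|_{N-3}\lesssim\epsilon_1s^{-\delta},\qquad e_0\lesssim\epsilon_1s^{q-\delta}. \tag{5.5}$$
Let $a$ be smooth and let $u'$ be a component of $(\partial u,u/\tau)$. Then
$$|a(u,\omega)-a(0,\omega)|_k\lesssim|u|_k\quad(k\le N+1),\qquad|a(u,\omega)u'|_k\lesssim t^{-q}s^{-2}e_k\quad(k\le N). \tag{5.6}$$
Indeed, in each product given by the chain rule, all factors but one are controlled by (5.5). For the second bound, if the remaining factor is not a derivative of $u'$, the product is $O(t^{-1}|u|_k)$. In either case (5.3) applies.

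### 5.3 The scaling multiplier

Null structures in massless Vlasov equations are familiar near Minkowski space [3]. The form needed here is the following.

**Lemma 5.4 (Null structure).** *Let $q=1$. One can write $\mathbf Y=\sum_Zc_Z\widehat Z$ with*
$$\sum_Z|c_Z|_k+|\partial H|_k+|\partial h|_k\lesssim ws^{-3}e_k,\qquad k\le N. \tag{5.7}$$

*Proof.* We have $t\partial_iH=L_iH-z^i\partial_tH-t\omega_i\partial_tH$ and $\omega_i\nabla^\omega_i=0$. Therefore
$$\mathbf Y=(v-\omega)\cdot\nabla-\big(L_iH-z^i\partial_tH\big)\big(t^{-1}\widehat L_i-\partial_i-y^i\partial_t\big).$$
By (5.3) and (5.6),
$$|v-\omega|_k+|L_iH|_k\lesssim(ts)^{-1}e_k,\qquad|\partial H|_k+|\partial h|_k\lesssim t^{-1}s^{-2}e_k.$$
We conclude using $t^{-1}\le2ws^{-2}$ and $|z|_k\lesssim tw/s$. ∎

*Proof of Theorem 2.2.*

1. **Boundary terms.** By Lemma 5.2, $t\le s^2$, and (5.5),
$$|\mathcal R|\lesssim t^2s^{-2}|h|\,e[\chi]^2\lesssim\epsilon_1e[\chi]^2.$$
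Also $t-x\cdot v=w+O(t|h|)\approx w$. The fluxes in (3.2) and (3.3) are thus comparable to $\|e[\chi]\|_s^2$ and $\|n[\Theta]\|_s^2$. In the same way $g^{\alpha\beta}x_\alpha x_\beta\le-s^2/2$, so the hyperboloids remain spacelike.

2. **Deformation terms.** In (3.2), the terms containing $G$ on the right are bounded by $t|h|_1e[\chi]^2\lesssim s^{-\delta}e[\chi]^2$. In (3.3), Lemmas 5.1 and 5.4 give
$$s^2t^2\big\langle|\mathbf Yw+w\operatorname{div}\mathbf X|\,\Theta^2\big\rangle\lesssim s^{-1}e_0\,n[\Theta]^2\lesssim s^{-\delta}n[\Theta]^2.$$

3. **Source terms.** The remaining integrands are at most $2e[\chi]\,s^2t\,|g^{\alpha\beta}\partial_\alpha\partial_\beta\chi|$ and $2n[\Theta]\,s^2t\,\|\mathbf X\Theta\|_\omega$.

4. **Conclusion.** Since $s^{-1-\delta}$ is integrable, the Cauchy–Schwarz and Gronwall inequalities give (2.5) and (2.6). ∎

### 5.4 Commutator estimates

**Proposition 5.5 (Commuted equations).** *A solution of the reduced system obeying (2.4) satisfies, for $|I|\le N$,*
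$$s^2t\,|g^{\alpha\beta}\partial_\alpha\partial_\beta Z^I\psi|\lesssim s^2t\,|W|_N+s^{-q}P_{N-4}P_N, \tag{5.8}$$
$$s^2t\,\|\mathbf X\widehat Z^I\theta\|_\omega\lesssim e_N+s^{-q}P_{N-4}P_N, \tag{5.9}$$
$$s^2t\,|W|_N\lesssim\frac st\,(e_N+n_N). \tag{5.10}$$

*Proof.* Below, $j,k\le N$ and $j+k\le N+1$. Since $N\ge8$, we have $P_jP_k\le P_{N-4}P_N$.

1. **Wave equation.** Each $[\Box_\eta,Z]$ is a constant multiple of $\Box_\eta$. So $g^{\alpha\beta}\partial_\alpha\partial_\beta Z^I\psi$ is a combination of $Z^JW$ and $Z^J(\tau^qQ)$ with $|J|\le N$, and of $Z^JG\,\partial^2Z^{J'}\psi$ with $|J|+|J'|\le N$ and $|J'|<N$. Multiply by $s^2t$ and use (5.2), (5.3), and (5.6).

   - The terms containing $G$ are $O(t^{-q}P_je_k)$.
   - Quadratic terms of the first kind give $O(t^{1-q}s^{-2}e_je_k)$.
   - Those of the second kind occur only for $q=1$, and give $O(t^{-2}P_jn_k)$.

   Since $s\le t\le s^2$, (5.8) follows.

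2. **Transport equation.** By (5.1), there are polynomials $b_J$ such that
$$\mathbf X\widehat Z^I\theta=[\mathbf Y,\widehat Z^I]\theta+\widehat Z^I\mathbf X\theta+\sum_{|J|<|I|}b_J(\omega)\,\widehat Z^J(\mathbf X\theta-\mathbf Y\theta).$$
Using (2.2), Lemma 5.4, and the Lie algebra property, we get
$$|\mathbf X\widehat Z^I\theta|\lesssim|\partial H|_N+\sum_{j,k}ws^{-3}e_j\,|\theta|_k.$$
Since $|\partial H|_N\lesssim t^{-1}s^{-2}e_N$, this gives (5.9).

3. **Coupling term.** By (5.1), $|W|_N\lesssim t^{-2}|\psi|_N+t^{-1}\langle|\theta|_N\rangle$. Now (5.2) gives (5.10). ∎

## 6. Boundedness of the energy and future stability

### 6.1 The bootstrap assumption

Suppose that the solution exists up to $\mathcal H_{s_1}$ and that
$$E(s)\le A\epsilon s^\sigma,\qquad s_0\le s\le s_1, \tag{6.1}$$
where $A\ge1$ and $A^2\epsilon\le1$. No constant below depends on $A$, $\epsilon$, or $s_1$. Extended by zero outside $\mathcal K$, the solution is defined on the entire slab $R+1\le t\le s_1$.

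By (5.4), assumption (2.4) holds with $\delta=(q-\sigma)/2$ when $\epsilon$ is small. Since $\sigma<q$, we also have
$$\sup_{\mathcal H_s}s^{-q}P_{N-4}^2+\|s^{-q}P_{N-4}P_N\|_s\lesssim A^2\epsilon^2s^{2\sigma-q}\log^2s\lesssim\epsilon s^\sigma. \tag{6.2}$$
Theorem 2.2 and Proposition 5.5 then give
$$E_W(s)\lesssim\epsilon s^\sigma+\int_{s_0}^s\big\|s'^2t|W|_N\big\|_{s'}\frac{ds'}{s'},\qquad E_V(s)\lesssim\epsilon s^\sigma+\int_{s_0}^sE_W(s')\frac{ds'}{s'}. \tag{6.3}$$
In particular, by (5.10),
$$E(s)\lesssim\epsilon s^\sigma+\int_{s_0}^sE(s')\frac{ds'}{s'}. \tag{6.4}$$
This alone allows growth by a large power of $s$. The factor $s/t$ in (5.10) confines the difficulty to the region $s\ge\kappa t$, for a small $\kappa$.

### 6.2 Main estimates for the coupling term

**Lemma 6.1 (Long wavelengths).** *For every $\Xi\ge1$, the spatial Fourier transform of $W$ satisfies*
$$|\mathcal F_xW(t,\xi)|\le C_\Xi\,\epsilon t^\sigma,\qquad R+1\le t\le s_1,\quad t|\xi|\le\Xi.$$

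*Proof.* Insert (5.2), (5.3), and (5.7) into (4.4), and then use (6.2). This gives
$$|\mathcal N|\lesssim t^{1-q}s^{-2-q}P_1^2\lesssim\epsilon\,t^{1-q}s^{\sigma-2}.$$
For $s\le s_0$ the final bound follows from the local theory. Since $\sigma>0$, we have $\int_{r<t}s^{\sigma-2}dx\lesssim t^{1+\sigma}$. Hence $|\mathcal F_x\mathcal N|\lesssim\epsilon\tau^{2-q+\sigma}$.

The assumption on $\sigma$ lets us choose $\lambda$ with $\max(2-q,0)<\lambda<2-q+\sigma$. Then $\|e^{B\log\tau}\|\lesssim\tau^\lambda$ for $\tau\ge1$. By Duhamel's formula for (4.3), the function $m(\tau)=\tau^{-\lambda}|\mathcal F_xU(\tau,\xi)|$ obeys
$$m(\tau)\lesssim\epsilon\tau^{2-q+\sigma-\lambda}+\int_1^\tau\big(|\xi|+\tau'|\xi|^2\big)m(\tau')\,d\tau'.$$
The kernel has integral at most $\Xi+\Xi^2$. Gronwall's inequality thus gives $|\mathcal F_xU|\le C_\Xi\epsilon\tau^{2-q+\sigma}$. Finally, $|\mathcal F_xW|\lesssim\tau^{q-2}|\mathcal F_xU|$. ∎

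The next statement is a version of the velocity averaging lemmas in [6, 8, 18]. We denote by $\mathcal F$ the spacetime Fourier transform, with variable $\bar\xi=(\xi_0,\xi)$.

**Lemma 6.2 (Short wavelengths).** *Suppose that $\mathbf X_0\Theta=F_0+\operatorname{div}_xF_1+\operatorname{div}_\omega F_2$ on $\mathbb R^4\times\mathbb S^2$. For $b\in C^1(\mathbb S^2)$, $0<\iota<1/4$, and $\Xi\ge1$,*
$$\|\mathcal F\langle b\Theta\rangle\|_{L^2(|\bar\xi|\ge\Xi)}\lesssim_b\iota^{1/2}\|\Theta\|_{L^2}+\iota^{-2}\Big(\Xi^{-1}\|(F_0,F_2)\|_{L^2}+\|F_1\|_{L^2}\Big).$$

*Proof.* Put $d=\xi_0+\omega\cdot\xi$. The set $\{\omega:|d|\le2\iota|\bar\xi|\}$ is empty if $|\xi|<|\bar\xi|/4$. Otherwise it is a band of area $O(\iota)$.

Let $\Lambda_0$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. By Cauchy–Schwarz, the part $b\,\Lambda_0(d/(\iota|\bar\xi|))$ of $b$ contributes the first term.

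Write the remaining part as $id\cdot m$. Then $|m|+|\nabla^\omega m|\lesssim_b\iota^{-2}|\bar\xi|^{-1}$. By the equation, its contribution is
$$\big\langle m\,\mathcal FF_0+im\,\xi\cdot\mathcal FF_1-\nabla^\omega m\cdot\mathcal FF_2\big\rangle.$$
Plancherel's theorem completes the proof. ∎

We now combine the two lemmas. Write $F_T(t,x)=T^3F(Tt,Tx)$ and $D_\kappa=\{1\le t\le2,\ s\ge\kappa t\}$.

**Proposition 6.3 (Interior estimate).** *For all $\kappa,\rho\in(0,1)$, $|I|\le N$, and $2s_0^2\le T\le s_1/4$,*
$$\|(Z^IW)_T\|_{L^2(D_\kappa)}\le(\rho A+C_{\kappa,\rho})\,\epsilon T^\sigma.$$

*Proof.* Fix a smooth cutoff $\Lambda$, equal to $1$ on $D_\kappa$ and supported in $D'=\{1/2<t<4,\ s>\kappa t/2\}$. Put $F=\Lambda\,(Z^IW)_T$. On $TD'$, the quantities $s,t,\tau,w$ are comparable to $T$, with constants depending on $\kappa$.

The set $\mathcal K\cap\{T/2\le t\le4T\}$ lies in $\{s_0\le s\le4T\}$, and $\frac{ds}s\frac{dx}{t^3}=\frac{dt\,dx}{s^2t^2}$. So (6.1), (6.2), and (5.9) give
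$$\int_{T/2}^{4T}\!\!\int\Big(e_N+n_N+s^2t\sum_{|J|\le N}\|\mathbf X\widehat Z^J\theta\|_\omega\Big)^2\frac{dx\,dt}{s^2t^2}\lesssim(A\epsilon T^\sigma)^2. \tag{6.5}$$

1. **High frequencies.** By (5.1), the components of $F$ are finite linear combinations of
$$\Lambda\,\big((Z^{J'}\tau^{-2})Z^J\psi\big)_T\qquad\text{and}\qquad\langle b\Theta\rangle,\quad\Theta=\Lambda\,\big((Z^{J'}\tau^{-1})\widehat Z^J\theta\big)_T,$$
with $|J|+|J'|\le N$ and $b$ a polynomial. By (5.2) and (6.5), terms of the first type have $H^1(\mathbb R^4)$ norm at most $C_\kappa A\epsilon T^\sigma$.

   For the second type, let $\mathbf X'=\partial_t+v\cdot\nabla-T(\nabla H)\cdot\nabla^\omega$, with $v$ and $\nabla H$ evaluated at $(Tt,Tx,\omega)$. By (6.5), both $\Theta$ and $\mathbf X'\Theta$ have $L^2$ norm at most $C_\kappa A\epsilon T^\sigma$. The equation of Lemma 6.2 holds with
$$F_0=\mathbf X'\Theta+(\operatorname{div}\mathbf X')\Theta,\qquad F_1=(\omega-v)\Theta,\qquad F_2=T(\nabla H)^\top\Theta,$$
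where $\top$ is the projection tangent to the sphere. By (5.4), $T|\partial h|\lesssim1$ and $|v-\omega|\lesssim A\epsilon$ on $TD'$. Therefore
$$\|\mathcal FF\|_{L^2(|\bar\xi|\ge\Xi)}\le C_\kappa\big(\iota^{1/2}+\iota^{-2}\Xi^{-1}+\iota^{-2}A\epsilon\big)A\epsilon T^\sigma. \tag{6.6}$$

2. **Low frequencies.** By (5.10), $|W|\lesssim s^{-1}t^{-2}(e_N+n_N)$. Cauchy–Schwarz and (6.5) give
$$\int_{1/2}^4\sup_\xi|\mathcal F_xW_T|\,dt\le\int_{1/2}^4\!\!\int|W_T|\,dx\,dt\lesssim A\epsilon T^\sigma.$$
On the other hand, $\mathcal F_xW_T(t,\xi)=\mathcal F_xW(Tt,\xi/T)$. For $|\xi|\le\Xi'$, Lemma 6.1 bounds this by $C_{\Xi'}\epsilon T^\sigma$.

   A test function $\Lambda'$ supported in $D'$ satisfies $|\mathcal F_x\Lambda'|\lesssim(1+|\xi|)^{-4}\|\Lambda'\|_{C^4}$. Splitting Parseval's formula at $|\xi|=\Xi'$, we find
$$\Big|\int W_T\Lambda'\,dx\,dt\Big|\lesssim\|\Lambda'\|_{C^4}\big(C_{\Xi'}+A/\Xi'\big)\epsilon T^\sigma.$$
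In the integral defining $\mathcal FF(\bar\xi)$, move the fields $Z$ onto the cutoff and the exponential. The rescaling leaves the homogeneous fields unchanged and multiplies translations by $T^{-1}$. For $|\bar\xi|\le\Xi$, the resulting test function has $C^4$ norm at most $C_{\kappa,\Xi}$. Hence
$$\|\mathcal FF\|_{L^2(|\bar\xi|\le\Xi)}\le C_{\kappa,\Xi}\big(C_{\Xi'}+A/\Xi'\big)\epsilon T^\sigma. \tag{6.7}$$

3. **Conclusion.** Add (6.6) and (6.7), and recall that $A^2\epsilon\le1$. Choose $\iota$ small, then $\Xi$ large, and then $\Xi'$ large, in terms of $\kappa$ and $\rho$. ∎

### 6.3 Closing the bootstrap argument

*Proof of Theorem 2.1.* Put $s_2=\kappa s_1/4$ and $\mathcal M=\sup_{[s_0,s_2]}s^{-\sigma}E(s)$. If $s_2<s_0$, put $\mathcal M=0$.

1. **Estimate up to $s_2$.** Let $s\le s_2$. We split the first integral in (6.3) into three parts.

   - The region $s'\le\kappa t$ contributes at most $C\kappa\mathcal Ms^\sigma$, by (5.10).
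   - The region $t\le4s_0^2$ contributes at most $C\epsilon$, by (5.10), (6.4), and Gronwall's inequality.
   - The rest is covered by the sets $TD_\kappa$, with $T$ dyadic and $2s_0^2\le T\le s/\kappa\le s_1/4$. On each of them $\kappa T\le s'\le2T$. Cauchy–Schwarz in $s'$ and Proposition 6.3 bound its contribution by $C_\kappa(\rho A+C_{\kappa,\rho})\epsilon T^\sigma$.

   Summing over $T$ bounds $E_W$. The second inequality in (6.3) then bounds $E_V$. We arrive at
$$\mathcal M\le C\kappa\mathcal M+C_\kappa(\rho A+C_{\kappa,\rho})\epsilon,$$
with $C$ independent of $\kappa$. We fix $\kappa$ so that $C\kappa\le1/2$, and absorb the first term.

2. **Estimate up to $s_1$.** For $s\ge\max(s_0,s_2)$, (6.4) gives
$$E(s)\lesssim(\epsilon+\mathcal M)s^\sigma+\int_{\max(s_0,s_2)}^sE(s')\frac{ds'}{s'}.$$
Since $s_1/s_2=4/\kappa$, Gronwall's inequality and Step 1 yield
$$E(s)\le C'_\kappa(\rho A+C_{\kappa,\rho})\,\epsilon s^\sigma,\qquad s_0\le s\le s_1.$$
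Choose $\rho$ with $C'_\kappa\rho\le1/4$. Next choose $A\ge4C'_\kappa C_{\kappa,\rho}$, large enough that (6.1) is strict at $s_0$. Finally take $\epsilon_0$ small. Then (6.1) holds with $A/2$ in place of $A$.

3. **Global existence and decay.** On bounded intervals of $s$, the sets $\mathcal H_s\cap\mathcal K$ are compact and uniformly spacelike. There $E$ controls the Sobolev norm of Section 4.2, because $\nabla^\omega_i=\widehat L_i-L_i$. By continuity, the solution is global and (6.1) holds for all $s$. The pointwise bounds in (2.3) follow from (5.2) and (5.4).

4. **Geodesic completeness.** Consider an affinely parametrized future causal geodesic, with momentum $p_\alpha=\bar g_{\alpha\beta}\dot x^\beta$. It satisfies $g^{\alpha\beta}p_\alpha p_\beta=-m^2\tau^{2q}$ for a constant $m\ge0$. Since $h$ is small,
$$\tau^{2q}\dot\tau=g^{0\alpha}p_\alpha\approx|p|+m\tau^q,\qquad\Big|\frac{dp_i}{d\tau}\Big|\lesssim|\partial h|\,\big(|p|+m\tau^q\big).$$
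By (2.3), $\sup_x|\partial h|\lesssim\epsilon t^{-1-q+\sigma}\log t$, which is integrable in time. Hence $|p|\le C\tau^q$ and $\dot\tau\le C\tau^{-q}$, with $C$ depending on the geodesic. The geodesic therefore extends to all $\tau$ and has infinite affine length.

   Causal curves have bounded coordinate speed, so the slices of constant $\tau$ are Cauchy. A future complete development has no proper globally hyperbolic extension to the future, so ours is maximal. ∎

## Appendix A. Proof of technical results

*Proof of Lemma 4.1.* The conformal transformation law gives
$$\mathrm{Ric}_{\mu\nu}(\bar g)=\mathrm{Ric}_{\mu\nu}(g)+\frac{2q}\tau\Gamma^0_{\mu\nu}+\frac{2q(q+1)}{\tau^2}\tau_\mu\tau_\nu+\Big(\frac q\tau g^{0\alpha}\Gamma_\alpha-\frac{q(2q-1)}{\tau^2}g^{00}\Big)g_{\mu\nu}.$$
Up to terms quadratic in $\partial h$, one has $\mathrm{Ric}_{\mu\nu}(g)=-\frac12g^{\alpha\beta}\partial_\alpha\partial_\beta h_{\mu\nu}+\partial_{(\mu}\Gamma_{\nu)}$. To first order,
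$$g^{00}=-1-h_{00},\qquad \Gamma^0_{\mu\nu}=\tfrac12\partial_\tau h_{\mu\nu}-\partial_{(\mu}h_{\nu)0}.$$
When (4.1) is substituted, the terms $\partial_{(\mu}h_{\nu)0}$ cancel. Let $\mathcal D=\tau^2(\partial_\tau^2-\Delta)+2q\tau\partial_\tau$. The linear part of $\tau^2\mathrm{Ric}_{\mu\nu}(\bar g)$ is
$$\tfrac12\mathcal Dh_{\mu\nu}+2c\tau\,\tau_{(\mu}\partial_{\nu)}\varphi-2q\,\tau_{(\mu}h_{\nu)0}-qh_{00}\eta_{\mu\nu}+q(2q-1)h_{\mu\nu}-2c\varphi(\tau_\mu\tau_\nu+q\eta_{\mu\nu}). \tag{A.1}$$
We put $\zeta=qh_{00}+c\varphi$.

*Model (S).* The linear part of $\tau^2(d\phi\otimes d\phi+V\bar g)$ is
$$2c\tau\,\tau_{(\mu}\partial_{\nu)}\varphi+(2q-1)(qh_{\mu\nu}-c\varphi\,\eta_{\mu\nu}).$$
The scalar equation reads
$$g^{\alpha\beta}\partial_\alpha\partial_\beta\phi-g^{\alpha\beta}\Gamma_\alpha\partial_\beta\phi+\frac{2q}\tau g^{0\beta}\partial_\beta\phi=-\frac{c(2q-1)}{\tau^2}e^{-c\varphi/q}.$$
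The linearized system is therefore
$$\mathcal Dh_{00}=2\zeta,\qquad\mathcal Dh_{0i}=2qh_{0i},\qquad\mathcal Dh_{ij}=2\zeta\delta_{ij},\qquad\mathcal D\varphi=\frac cq\zeta. \tag{A.2}$$

*Model (V).* The right-hand side of (1.2) equals $3\tau^{-2}\langle(1+\theta)\mathcal T_{\mu\nu}\rangle$, where
$$\mathcal T_{\mu\nu}=\frac{\hat p_\mu\hat p_\nu}{|\det g|^{1/2}g^{0\alpha}\hat p_\alpha},\qquad\hat p=(-H,\omega).$$
To first order, $\mathcal Dh_{\mu\nu}-6\langle\theta\ell_\mu\ell_\nu\rangle$ is thus a constant linear function of $h$. By (2.1), the denominator of $\mathcal T$ is $1+\frac12h_{kk}-\frac12h_{kl}\omega_k\omega_l+O(|h|^2)$. We also have
$$\langle\omega_i\omega_j\rangle=\tfrac13\delta_{ij},\qquad \langle\omega_i\omega_j\omega_k\omega_l\rangle h_{kl}=\tfrac1{15}(h_{kk}\delta_{ij}+2h_{ij}).$$
Together with (A.1), this gives the spatial components
$$\mathcal Dh_{ij}=2h_{00}\delta_{ij}-\tfrac85h_{ij}-\tfrac45h_{kk}\delta_{ij}+6\langle\theta\omega_i\omega_j\rangle. \tag{A.3}$$

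In both models, the terms omitted from the equations are $G^{\alpha\beta}\partial_\alpha\partial_\beta u$ and quadratic terms. Finally,
$$g^{\alpha\beta}\partial_\alpha\partial_\beta\psi=\tau^q\Big(g^{\alpha\beta}\partial_\alpha\partial_\beta u+\frac{2q}\tau g^{0\beta}\partial_\beta u+\frac{q(q-1)}{\tau^2}g^{00}u\Big).$$
Passing to $\psi$ therefore removes the first-order part of $\mathcal D$, and (4.2) follows. ∎

*Proof of Lemma 4.2.* Up to errors $O(\tau|h||\partial h|)$, condition (4.1) reads
$$\begin{aligned}\tau\partial_\tau(h_{00}+h_{kk})&=-4\zeta+2\tau\partial_ih_{0i},\\ \tau\partial_\tau h_{0i}&=-2qh_{0i}+\tau\partial_jh_{ij}-\tfrac12\tau\partial_i(h_{kk}-h_{00}).\end{aligned}$$
For $h_{ij}$ and $\varphi$ we use (A.2) or (A.3), with $\mathcal D=(\tau\partial_\tau)^2+(2q-1)\tau\partial_\tau-\tau^2\Delta$. The linear part of (2.2) is
$$\tau\partial_\tau\theta=-\tau\,\omega\cdot\nabla\big(\theta-2h_{\mu\nu}\ell^\mu\ell^\nu\big).$$
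These equations have the form (4.3), and their errors satisfy (4.4).

The $\theta$-component of $BU$ vanishes. The spectrum of $B$ thus consists at most of $0$ and of the exponents $\lambda$ of homogeneous linear solutions proportional to $\tau^\lambda$ with $\theta=0$. On such solutions $\mathcal D$ acts as $\Pi=\lambda(\lambda+2q-1)$. The shift, the trace-free part of $h_{ij}$, and the scalar components decouple. The shift gives $\lambda=-2q$.

*Model (V).* The trace-free part gives $\lambda^2+\lambda+\frac85=0$, the known long-wavelength relation for collisionless radiation (compare [24]). The scalar components satisfy
$$(\lambda+4)h_{00}+\lambda h_{kk}=0,\qquad(\lambda^2+\lambda+4)h_{kk}=6h_{00}.$$
The determinant of this system is $(\lambda+2)(\lambda^2+3\lambda+8)$. All these roots have negative real part.

*Model (S).* The trace-free part gives $\Pi=0$, that is, $\lambda\in\{0,1-2q\}$. The scalar components satisfy
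$$\lambda(h_{00}+h_{kk})=-4\zeta,\qquad\Pi h_{kk}=6\zeta,\qquad\Pi\varphi=\frac cq\zeta.$$
If $\Pi\ne0$, a nontrivial solution has $\zeta\ne0$. Multiplying $\zeta=qh_{00}+c\varphi$ by $\lambda\Pi$ and using $c^2=2q(q+1)$, we obtain
$$0=(\lambda+4q)\Pi+(4q-2)\lambda=\lambda(\lambda+2q+1)(\lambda+4q-2).$$
The spectrum is therefore contained in $\{0,\,1-2q,\,-2q,\,-1-2q,\,2-4q\}$. Each of these numbers is at most $\max(2-q,0)$. ∎
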